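# Blocks with an elementary abelian defect group over a $p$-adic ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a block of a finite group with elementary abelian defect groups is determined over a $p$-adic ring, up to Morita equivalence, by its reduction to characteristic $p$. The prime and the rank are arbitrary, and the classification of finite simple groups is not used. More precisely, every Morita equivalence, derived equivalence or stable equivalence of Morita type between such blocks lifts to characteristic zero after a twist by an automorphism. The proof combines deformation theory with a Brauer homomorphism for Hochschild cohomology.

## Introduction

Fix an algebraically closed field $k$ of characteristic $p>0$, with ring of Witt vectors $W$. Let $\mathcal O$ be any complete discrete valuation ring of characteristic $0$ with residue field $k$. Then $W\subseteq\mathcal O$, and the block idempotents of $\mathcal OG$ lie in $WG$.

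A Morita equivalence between blocks over $\mathcal O$ reduces to one over $k$. Holm, Kessar and Linckelmann [11] asked whether, conversely, the Morita class over $k$ determines that over $\mathcal O$. This was known for cyclic and Klein four defect groups, and they proved it for the class of $k\tilde A_4$ with $p=2$. Eisele obtained uniqueness theorems for lifts of further tame blocks [6, 8] and of the blocks of $SL_2(p^f)$ in defining characteristic [7]. These arguments start from explicit quivers with relations. Other information over $\mathcal O$ comes from the classification of finite simple groups, as in [1, 5]. The finiteness theorem announced in [15] gives finitely many classes over $\mathcal O$, but not uniqueness.

Some hypothesis is necessary: the $2$-groups in [9] have isomorphic group algebras over $k$, but by [18] not over $W$. We answer the question for all elementary abelian defect groups.

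**Theorem A.** *Let $G$, $H$ be finite groups, and let $b$, $c$ be blocks of $\mathcal OG$, $\mathcal OH$, with images $\bar b$, $\bar c$ in $kG$, $kH$. Suppose that $b$ has an elementary abelian defect group. If $kG\bar b$ and $kH\bar c$ are Morita equivalent, then so are $\mathcal OGb$ and $\mathcal OHc$. The same holds for derived equivalence.*

To our knowledge, for odd $p$ this is new already for the defect group $C_p\times C_p$. It shows that the algebra $kG\bar b$ determines the decomposition matrix of $b$ and the centre of $\mathcal OGb$. It also shows that, for these blocks, the derived equivalence in Broué's abelian defect group conjecture [4] exists over $\mathcal O$ as soon as it exists over $k$.

Theorem A follows from a statement about individual equivalences. We write $\operatorname{Aut}(A)^0$ for the identity component of the algebraic group of automorphisms of a $k$-algebra $A$.

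**Theorem B.** *Let $B=WGb$ and $B'=WHc$ be blocks with reductions $A$ and $A'$, where $b$ has a nontrivial elementary abelian defect group. Let $X$ be an $A$-$A'$-bimodule inducing a Morita equivalence or a stable equivalence of Morita type, or a two-sided tilting complex of such bimodules. Then for some $\gamma\in\operatorname{Aut}(A)^0$ the twist ${}_\gamma X$ is the reduction of a $B$-$B'$-bimodule, or complex of bimodules, inducing an equivalence of the same kind.*

We deduce Theorem B from a characterisation of $B$ among all lifts of $A$.

**Theorem C.** *Let $B=WGb$ be a block with an elementary abelian defect group, and set $A=B/pB$. Let $\Lambda$ be a $W$-order with an identification $\Lambda/p\Lambda=A$. Assume that*

*(i) $p\cdot HH^n(\Lambda)=0$ for all $n>0$;*

*(ii) the reductions of $\Lambda$-lattices generate the Grothendieck group of finitely generated $A$-modules.*

*Then there is an algebra isomorphism $\Lambda\cong B$ whose reduction modulo $p$ lies in $\operatorname{Aut}(A)^0$.*

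The lifts of $A$ modulo $p^2$ are parametrised by $HH^2(A)$. We show that those coming from orders as in Theorem C lie in one linear subspace, and that each has a dense $\operatorname{Aut}(A)^0$-orbit in that subspace. So they form a single orbit. Both facts are proved by passing to centralisers of $p$-subgroups. The three theorems are proved at the end of Section 3.

The deformation theory is Gerstenhaber's [10]. Moving a lift across a derived equivalence is the method of Eisele [6], based on Rickard [16]. Obstructions to integrating derivations, in equal and mixed characteristic, are studied in [3, 13]. Proposition 1.1 is close to the centraliser formulas for products and brackets in [20, 2]. One step in Proposition 3.3 is a variant of a result of Watanabe [21] on centres of blocks.

**Notation.** An order is a $W$-algebra which is free of finite rank over $W$, and a bar denotes reduction modulo $p$. The Hochschild complex $C^*(\Lambda)$ carries the cup product, Gerstenhaber's composition $\circ$ and the bracket $[\,,]$. Its differential is taken to be $\partial=[m,-]$, where $m$ is the multiplication. This differs from the usual differential by signs depending only on the degree, which play no role below. For $\theta\in HH^2$ the square $\theta\circ\theta\in HH^3$ is well defined in every characteristic. For $\delta\in HH^1$ and $z$ central, $[\delta,z]$ is the value at $z$ of a derivation representing $\delta$.

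The Bockstein operator $d_\Lambda$ on $HH^*(\bar\Lambda)$ sends the class of $\bar f$ to that of $\partial f/p$. It has square zero and is a graded derivation for both the cup product and the bracket. The long exact sequence for multiplication by $p$ shows that *if $\Lambda$ satisfies (i), then $d_\Lambda$ is exact in positive degrees.* For group algebras and their blocks we write $\beta$ for this operator. It vanishes on the centre.

For an elementary abelian $p$-group $Q$ we put $H^*(Q)=H^*(Q,k)$ and write $\beta$ for its $k$-linear Bockstein. We use three standard facts:

- $pH^n(Q,W)=0$ for $n>0$.
- Transfers to $H^*(Q)$ from proper subgroups are zero.
- The class of a $2$-cocycle $c$ lies in $\beta H^1(Q)$ if and only if $\operatorname{alt}(c)(x,y)=c(x,y)-c(y,x)$ vanishes.

For block theory, including Brauer pairs and source idempotents, see [14].

## 1 Brauer homomorphisms in Hochschild cohomology

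Let $G$ be any finite group and $Q$ an elementary abelian $p$-subgroup. Set $C=C_G(Q)$ and $M=k[G\setminus C]$. The projection $\pi:kG\to kC$ along $M$ is a map of $kC$-bimodules. Restricting a cochain to $kC$ and composing with $\pi$ therefore defines a chain map
$$\operatorname{br}_Q:C^*(kG)\longrightarrow C^*(kC).$$
It exists over $W$ too, so it commutes with $\beta$ on cohomology. On the centre it is the Brauer homomorphism $\operatorname{Br}_Q$.

These maps are transitive in $Q$. In both proofs below we may thus assume that $Q=\langle x\rangle$ has order $p$. Then $M$ is a free $kQ$-module under conjugation, and $M^Q=\operatorname{Tr}(M)$, where $\operatorname{Tr}(a)=\sum_{i=0}^{p-1}x^iax^{-i}$.

**Proposition 1.1.** *The map $\operatorname{br}_Q:HH^*(kG)\to HH^*(kC)$ preserves cup products, brackets, and the squares $\theta\circ\theta$ of classes of degree $2$.*

*Proof.* For an $n$-cochain $f$, let $f'$ be the collection of its components
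$$(kC)^{\otimes n}\to M,\qquad (kC)^{\otimes(j-1)}\otimes M\otimes(kC)^{\otimes(n-j)}\to kC\quad(1\le j\le n).$$
By the coboundary formula, $f'=0$ implies $(\partial f)'=0$. So the $f'$ form a quotient complex $\mathfrak q$ of $C^*(kG)$. Its terms are free $kQ$-modules under conjugation.

We claim that every Hochschild class has a representative $f$ for which $f'$ is $Q$-invariant. Let $U=kG\otimes(kG)^{\mathrm{op}}$. Tensoring the bar resolution with a free $kQ$-resolution of $k$ identifies the hypercohomology $H^*(Q,C^*(kG))$ with $\operatorname{Ext}^*_{U\rtimes Q}(kG,kG)$. The edge map to $HH^*(kG)$ becomes restriction to $U$. This restriction is surjective, because $U\rtimes Q$ acts on $kG$ through the retraction $U\rtimes Q\to U$ sending $x$ to $x\otimes x^{-1}$. Hence the image in $H^*(\mathfrak q)$ of any Hochschild class comes from $H^*(Q,\mathfrak q)=H^*(\mathfrak q^Q)$. Adding a suitable coboundary to $f$ proves the claim.

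Let $f,g$ be representatives of this kind. On arguments from $kC$, their values lie in $kC\oplus\operatorname{Tr}(M)$. Moreover $\pi f$ vanishes when one argument lies in $\operatorname{Tr}(M)$ and the others in $kC$, since the $p$ summands of the trace contribute equally. For the same reason $\pi(\operatorname{Tr}(M)\operatorname{Tr}(M))=0$. Thus $\operatorname{br}_Q$ preserves both $f\cup g$ and $f\circ g$ at the level of cochains. $\square$

Let $R$ be a finite-dimensional commutative local $k$-algebra with maximal ideal $\mathfrak m$. Let $R'\to R$ be a small extension, so that its kernel $k\varepsilon$ is annihilated by the maximal ideal $\mathfrak m'$ of $R'$. Suppose that $\varphi$ is an automorphism of $RG$ which is the identity modulo $\mathfrak m$. For an $R'$-linear lift $\tilde\varphi$ we have
$$\tilde\varphi(a)\tilde\varphi(a')-\tilde\varphi(aa')=\varepsilon f(a,a')$$
with $f$ a $2$-cocycle on $kG$. Its class $o(\varphi)\in HH^2(kG)$ is the obstruction to lifting $\varphi$ to an automorphism of $R'G$. It is unchanged if we compose $\varphi$ with conjugation by an element of $1+\mathfrak mRG$.

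**Proposition 1.2.** *There is an automorphism $\varphi_Q$ of $RC$, equal to the identity modulo $\mathfrak m$, such that $o(\varphi_Q)=\operatorname{br}_Q(o(\varphi))$.*

*Proof.* We first arrange, by such a conjugation, that $u=\varphi(x)$ lies in $Z(RC)$. By induction on $\dim R$ we may assume this modulo an element $\eta\in\mathfrak m$ with $\eta\mathfrak m=0$. Write $u=u_0(1+\eta a)$ with $u_0\in Z(RC)$ and $a\in kG$. Then
$$1=u^p=u_0^p+\eta\operatorname{Tr}(a).$$
Since $\operatorname{Tr}(a)\in M$, we get $\operatorname{Tr}(a)=0$. As $M$ is free, the $M$-component of $a$ has the form $a'-x^{-1}a'x$. Conjugation by $1+\eta a'$ removes it. So we may assume $u\in RC$.

Conjugation by $x$ and conjugation by $u$ define $RQ$-module structures on $RG$, which are isomorphic through $\varphi$. Both preserve $RC$ and $RM$, and in both $RM$ is free, since its reduction $M$ is free. Comparing the lengths of the fixed submodules shows that $u$ centralises $RC$. This completes the induction.

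For $c\in C$, the element $\varphi(c)$ commutes with $u$. Its $RM$-component is therefore a $u$-fixed element of $\mathfrak mRM$, and so is the trace under $\langle u\rangle$ of an element of $\mathfrak mRM$. Lift $u$ to $Z(R'C)$, and let $\tau$ be conjugation by this lift. Then $\pi\tau=\pi$, and $\tau^p$ is the identity on $\mathfrak m'R'G$. Choose $\tilde\varphi$ so that
$$\tilde\varphi(c)=\psi(c)+n(c),\qquad \psi(c)\in R'C,\qquad n(c)=\sum_{i=0}^{p-1}\tau^i(v(c)),\qquad v(c)\in\mathfrak m'R'M.$$
Each $n(c)$ is fixed by $\tau$, so $\pi(n(c)n(c'))=p\,\pi(v(c)n(c'))=0$. Applying $\pi$ to the equation defining $f$ gives
$$\psi(c)\psi(c')-\psi(cc')=\varepsilon\operatorname{br}_Q(f)(c,c').$$
Take for $\varphi_Q$ the reduction of $\psi$ modulo $\varepsilon$. $\square$

## 2 The algebra $A$

From now on $B=WGb$ is a block with an elementary abelian defect group $D$, and $A=\bar B$. Theorems A and C are clear for $D=1$, so we assume $D\ne1$.

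Fix a maximal Brauer pair $(D,e_D)$. For $Q\le D$ let $(Q,e_Q)$ be the Brauer pair it contains, and put
$$A_Q=kC_G(Q)e_Q,\qquad Z_Q=Z(A_Q),\qquad E_Q=N_{C_G(Q)}(D,e_D)/C_G(D).$$
Since $D$ is abelian, $A_Q$ is a block with defect group $D$ and maximal pair $(D,e_D)$. The $E_Q$ are subgroups of the $p'$-group $E=E_1$. We have $A_1=A$ and $Z_D=kDe_D\cong kD$. An element $y\in Q$ is identified with $ye_Q\in Z_Q$.

For $Q\le Q'\le D$ define
$$HH^*(A_Q)\to HH^*(A_{Q'}),\qquad \theta\mapsto\theta_{Q'}=e_{Q'}\operatorname{br}_{Q'}(\theta).$$
These maps are unital and transitive, commute with $\beta$, and preserve the operations in 1.1.

We use the ring isomorphism $HH^*(kC)\cong H^*(C,kC)$, for the conjugation action, which multiplies $f(g_1,\dots,g_n)$ on the right by $(g_1\cdots g_n)^{-1}$. Restriction to the central subgroup $Q$ of $C=C_G(Q)$ gives a ring homomorphism commuting with $\beta$,
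$$r_Q:HH^*(A_Q)\to H^*(Q)\otimes Z_Q .$$
The definitions give, for $\theta\in HH^*(A_Q)$,
$$\operatorname{res}^{Q'}_Q r_{Q'}(\theta_{Q'})=(r_Q\theta)_{Q'},\tag{1}$$
where the subscript on the right is applied to the factor $Z_Q$. For $\delta$ of degree $1$, $\theta$ of degree $2$ and $x,y\in Q$, they give
$$r_Q(\delta)(y)=y^{-1}[\delta,y],\qquad \operatorname{alt}(r_Q\theta)(x,y)=\pm(xy)^{-1}[[\theta,x],y].\tag{2}$$

**Lemma 2.1.** *A class $\theta\in HH^*(A_Q)$ is zero if $r_{Q'}(\theta_{Q'})=0$ whenever $Q\le Q'\le D$. Moreover, $B$ satisfies conditions (i) and (ii) of Theorem C.*

*Proof.* Let $C=C_G(Q)$. Every $e_Q$-Brauer pair whose subgroup contains $Q$ is $C$-conjugate to one of the $(Q',e_{Q'})$. So for $Q\le Q'\le D$ the whole class $\operatorname{br}_{Q'}(\theta)$ restricts to zero on $Q'$.

Since $e_Q$ is a relative trace from $D$, the class $\theta$ is determined by its restriction to $D$. By Shapiro's lemma
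$$H^*(D,kC)=\bigoplus_gH^*(C_D(g)),$$
with $g$ running over representatives of the $D$-orbits on $C$. The component at $g$ is obtained by restricting to $Q'=C_D(g)\supseteq Q$ and taking the coefficient of $g$. Hence all components of $\theta$ vanish.

Over $W$, the same argument embeds $HH^n(B)$ in a direct sum of groups $H^n(Q',W)$, which proves (i). Condition (ii) is the surjectivity of the decomposition map. This holds over any complete discrete valuation ring of mixed characteristic [19, Theorem 33]. $\square$

**Lemma 2.2.** *The map $\theta\mapsto r_D(\theta_D)$ sends $HH^*(A_Q)$ onto $(H^*(D)\otimes kD)^{E_Q}$.*

*Proof.* The image clearly consists of invariants. Choose $a\in A_D$ with $\operatorname{Tr}_D^{C_G(D)}(a)=e_D$. Given $\eta\in H^*(D,kD)$, put $\theta=e_Q\operatorname{tr}_D^{C_G(Q)}(a\eta)$. To compute $r_D(\theta_D)$, apply the Mackey formula and project the coefficients to $A_D$. Double cosets outside $N_G(D)$ give transfers from proper subgroups of $D$ with trivial coefficients, which vanish. Elements of $N_G(D)$ not fixing $e_D$ contribute zero. What remains is $\sum_{g\in E_Q}{}^g\eta$, and $|E_Q|$ is prime to $p$. $\square$

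In particular $r_D$ is bijective, and we identify $HH^*(A_D)$ with
$$S=H^*(D)\otimes kD.$$
Let $\mathfrak j$ be the radical of $kD$, and let $\rho:S\to S/\mathfrak jS=H^*(D)$ be the quotient map. For $\theta\in HH^*(A_Q)$ we write $\rho(\theta)$ for $\rho(\theta_D)$.

**Lemma 2.3.** *If $z$ lies in the radical of $Z_Q$, then $z^p=0$.*

*Proof.* We use Külshammer's theorem [12]: in a block whose defect groups have exponent at most $p$, the $p$-th power of every nilpotent element is a sum of commutators $aa'-a'a$.

It suffices to treat $Q=1$. Let $g\in G$ have $p$-part $x$ and $p'$-part $s$, and let $t$ be the power of $s$ with $t^p=s^{-1}$. Put $z'=\operatorname{Br}_{\langle x\rangle}(z)$. The coefficient of $g$ in $z^p$ equals the coefficient of $x$ in $(z't)^p$. The element $z't$ is nilpotent and lies in a sum of blocks of $kC_G(x)$ with elementary abelian defect groups. So $(z't)^p$ is a sum of commutators in $kC_G(x)$, and its coefficient at the central element $x$ is zero. $\square$

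The subspace mentioned in the introduction is
$$N=\{\theta\in\beta HH^1(A):\rho(\theta)=0\}.$$

**Proposition 2.4.** *Let $\operatorname{IDer}(A)$ be the space of inner derivations of $A$. Then*
$$\dim\operatorname{Aut}(A)\ge\dim\operatorname{IDer}(A)+\dim N.$$

*Proof.* Let $V$ be the space of $\theta\in HH^2(A)$ such that $r_Q(\theta_Q)\in\beta H^1(Q)\otimes e_Q$ for all $Q\le D$. By 2.1 we have $\beta V=0$, so $V\subseteq\beta HH^1(A)$ by exactness. By (1), for $\theta\in V$ we have $r_Q(\theta_Q)=\operatorname{res}^D_Q\rho(\theta)\otimes e_Q$. So 2.1 gives $V\cap N=0$, and hence
$$\dim V+\dim N\le\dim HH^1(A).\tag{3}$$

We show that all obstructions lie in $V$. Let $R'\to R$ be a small extension, and let $\varphi$ be an automorphism of $R\otimes A$ which is the identity modulo $\mathfrak m$. Extend it by the identity on the other blocks, and take $\varphi_Q$ as in 1.2.

Let $y_1,\dots,y_j$ be a basis of $Q$, with dual basis $\lambda_1,\dots,\lambda_j$ of $H^1(Q)$. The elements $\varphi_Q(y_i)$ are central, so they lift to elements $z_i\in Z(R'C_G(Q))$. Write $z_i^p=1+\varepsilon c_i$. Lifting $\varphi_Q$ on $Q$ by monomials in the commuting elements $z_i$, we find that $o(\varphi_Q)$ restricts on $Q$ to $\pm\sum_i\beta\lambda_i\otimes c_i$. By 2.3 we have $z_i^pe_Q\in R'e_Q$, so $c_ie_Q\in ke_Q$. Thus $o(\varphi)\in V$.

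We finish with the usual count of equations. Write the completed local ring at the identity of the automorphism group scheme of $A$ as $k[[T_1,\dots,T_n]]/\mathfrak b$. Here $n=\dim\operatorname{Der}(A)$ and $\mathfrak b\subseteq\mathfrak n^2$, where $\mathfrak n=(T_1,\dots,T_n)$. For large $l$, the map
$$k[[T]]/(\mathfrak{nb}+\mathfrak n^l)\to R=k[[T]]/(\mathfrak b+\mathfrak n^l)$$
has kernel $\mathfrak b/\mathfrak{nb}$. Each nonzero linear form on this kernel defines a small extension of $R$ to which the universal automorphism does not lift. The obstruction depends linearly on the form. So $\mathfrak b$ is generated by at most $\dim V$ elements, and $\dim\operatorname{Aut}(A)\ge\dim\operatorname{Der}(A)-\dim V$. Now apply (3). $\square$

## 3 The order $\Lambda$

Let $\Lambda$ satisfy the hypotheses of Theorem C. Identify it with $B$ as a $W$-module, compatibly with the identification modulo $p$. Its multiplication is then $m+p\mu$, where $m$ is that of $B$. Associativity reads $\partial\mu+p\,\mu\circ\mu=0$. So $\bar\mu$ defines a class $\xi=\xi(\Lambda)\in HH^2(A)$, with
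$$\beta\xi+\xi\circ\xi=0,\qquad d_\Lambda=\beta+[\xi,-].$$
Two lifts have the same class exactly when they are isomorphic modulo $p^2$ by a map which is the identity modulo $p$.

By 1.1 we also have $\beta\xi_Q+\xi_Q\circ\xi_Q=0$ for every $Q\le D$. This says that $A_Q$ has an associative lift modulo $p^3$ with class $\xi_Q$. Its Bockstein
$$d=\beta+[\xi_Q,-]$$
has square zero and is a graded derivation for both products on $HH^*(A_Q)$. These operators commute with the maps $\theta\mapsto\theta_{Q'}$. For $Q=1$ we have $d=d_\Lambda$, which is exact in positive degrees.

For $z,z'\in Z_Q$ put
$$\{z,z'\}=[dz,z']=[[\xi_Q,z],z'].$$
This is an antisymmetric biderivation. Our aim is to show that it vanishes.

**Lemma 3.1.** *We have $\rho(\xi)=0$.*

*Proof.* Let $\tilde i\in B^D$ be a source idempotent whose image $i\in A^D$ satisfies $\operatorname{Br}_D(i)e_D\neq0$. Then $b=\operatorname{Tr}_D^G(a)$ for some $a\in B^D\tilde iB^D$. For a character $\chi$ of height zero in $b$, the value $\chi(a)=\chi(1)/|G:D|$ is a $p$-adic unit. It equals $\chi(a')$ for some $a'$ in the local ring $\tilde iB^D\tilde i$, so it is congruent to a multiple of $\chi(\tilde i)$. Hence $p\nmid\chi(\tilde i)$. By condition (ii) there is therefore a $\Lambda$-lattice whose reduction $U$ satisfies $p\nmid\dim iU$.

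For $x\in D$, let $s(x)$ be the action of $xb\in\Lambda$ on this lattice modulo $p^2$. Then
$$s(x)s(y)=(1+p\,c(x,y))s(xy),$$
where $c(x,y)=\bar\mu(x,y)(xy)^{-1}$ represents the restriction of $\xi$ to $D$. Lift the decomposition $U=iU\oplus(1-i)U$ to a decomposition of $W/p^2$-modules. The off-diagonal blocks of $s(x)$ are divisible by $p$. So the first diagonal blocks satisfy
$$s_1(x)s_1(y)=(1+p\,ic(x,y)i)s_1(xy).$$
Their determinants are $1$ modulo $p$, since $D$ is a $p$-group. Taking determinants shows that $\operatorname{res}_D\xi$ is killed by the $D$-invariant map $t:kG\to k$, $t(a)=\operatorname{tr}_U(ia)$.

On the nontrivial $D$-orbits in $G$, the map $t$ induces multiples of transfers, and so induces zero in cohomology. The remaining part of $\operatorname{res}_D\xi$ lies in $H^2(D)\otimes Z(kC_G(D))$. Let $\omega$ be the central character of $e_D$. For $z\in Z(kC_G(D))$, the element $izi-\omega(z)i$ of the local ring $iA^Di$ has nilpotent image under $\operatorname{Br}_D$, so it is nilpotent. Thus $t(z)=\omega(z)\dim iU$. We conclude that $(\dim iU)\rho(\xi)=0$. $\square$

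By (2) and 3.1, we have $dx\in\mathfrak jS$ for $x\in D$. Hence $d$ preserves $\mathfrak jS$ and induces an $E$-equivariant derivation $\bar d$ of $H^*(D)$ with $\bar d^{\,2}=0$.

**Lemma 3.2.** *There is an $E$-equivariant linear automorphism $L$ of $H^1(D)$ such that, for all $\lambda\in H^1(D)$, the classes $\bar d\lambda$ and $\beta L(\lambda)$ agree on every subgroup of order $p$. If $p=2$, then moreover $\{kD,kD\}\subseteq\mathfrak j^2$.*

*Proof.* Let $\lambda_1,\dots,\lambda_r$ be a basis of $H^1(D,\mathbb F_p)$. The quotient $P$ of $H^*(D)$ by its nilradical is a polynomial ring. Its variables are the $\beta\lambda_i$ if $p$ is odd, and the $\lambda_i$ if $p=2$. Let $q_i$ be the image of $\bar d\lambda_i$ in $P$.

If $\theta\in H^*(D)$ has odd degree, the image of $\bar d\theta$ in $P$ lies in $(q_1,\dots,q_r)$. For odd $p$ this is because $\theta=\sum\lambda_i\theta_i$ with the $\lambda_i$ nilpotent. For $p=2$ it is because the $\lambda_i$ generate $H^*(D)$.

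Let $\eta\in H^{2n}(G,k)$ with $n>0$, regarded as a class in $H^*(G,A)$. Then $d(\eta^p)=0$, so $\eta^p=d\theta$ for some $\theta$ by exactness. Applying $\rho$ shows that the image of $\operatorname{res}^G_D(\eta)^p$ in $P$ lies in $(q_1,\dots,q_r)$. By the Evens–Venkov theorem, $H^*(D)$ is finite over the image of $H^*(G,k)$. So $(q_1,\dots,q_r)$ has finite codimension in $P$.

For odd $p$, the $q_i$ are therefore a basis of $\beta H^1(D)$. Define $L$ by $\beta L(\lambda_i)=q_i$. Products of classes of degree one vanish on subgroups of order $p$, so $L$ has the required property.

For $p=2$, the $q_i$ form a regular sequence of quadrics, and
$$0=\bar dq_i=\sum_j\frac{\partial q_i}{\partial\lambda_j}\,q_j .$$
Such a sequence has no nonzero linear syzygies. So all the partial derivatives vanish, and the $q_i$ form a basis of the span $\beta H^1(D)$ of the $\lambda_j^2$. We define $L$ as before.

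Still with $p=2$, let $x,y\in D$ and put $w=\{x,y\}\in\mathfrak j$. For $\lambda\in H^1(D)\subseteq S$, apply $d$ to the equation $[\lambda,x]=\lambda(x)x$ and bracket the result with $y$. This gives
$$\lambda(x)w=[[d\lambda,x],y]+[\lambda,w]+\lambda(y)w .$$
Since $\operatorname{alt}(\bar d\lambda)=0$, formula (2) shows that $[[d\lambda,x],y]\in\mathfrak j$. Hence $[\lambda,w]\in\mathfrak j$ for all $\lambda$. So $w$ has no linear term, that is, $w\in\mathfrak j^2$. $\square$

**Proposition 3.3.** *We have $d(Z_Q)=0$ for all $Q\le D$. Consequently $\xi\in N$, and $d_\Lambda$ is injective on $HH^1(A)$.*

*Proof.* We argue by downward induction on $Q$. Let $I\subseteq Z_Q$ and $Y\subseteq HH^1(A_Q)$ consist of the classes $\theta$ with $\theta_{Q'}=0$ for all $Q<Q'\le D$. By induction, $d(Z_Q)\subseteq Y$. By 1.1, the ideal $I$ is stable under derivations, and $[Y,Z_Q]\subseteq I$. By 2.1, the map $r_Q$ is injective on $Y$.

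Extend a basis $y_1,\dots,y_j$ of $Q$ to a basis $y_1,\dots,y_s$ of $C_D(E_Q)$. Let $\lambda_1,\dots,\lambda_s$ be the dual basis of $H^1(D)^{E_Q}$. By 2.2 we can choose $w_l\in Z_Q$ with $(w_l)_D=y_l$, taking $w_l=y_l$ for $l\le j$. We can also choose $\nu_i\in HH^1(A_Q)$ with $(\nu_i)_D=\lambda_i$. The matrix $(w_l^{-1}[\nu_i,w_l])$ is the identity modulo the radical of $Z_Q$. After a $Z_Q$-linear change of the $\nu_i$ we thus have
$$[\nu_i,w_l]=\delta_{il}w_l,\qquad\rho(\nu_i)=\lambda_i .$$
Injectivity of $r_Q$ on $Y$ and formula (2) now give
$$\delta=\sum_{i\le j}y_i^{-1}[\delta,y_i]\,\nu_i\qquad(\delta\in Y).\tag{4}$$

Suppose that $s>j$. For $z\in I$, the class $z\nu_s$ lies in $Y$ and is zero by (4). So $zw_s=[z\nu_s,w_s]=0$, and $z=0$. Thus $I=0$, hence $Y=0$, and there is nothing more to prove. We may therefore assume $s=j$.

For $\theta\in HH^2(A_Q)$, define $\theta\langle y_l\rangle\in Z_Q$ by the condition that $r_Q(\theta)$ restricts on $\langle y_l\rangle$ to $\beta\lambda_l\otimes\theta\langle y_l\rangle$. Put $T_{il}=(d\nu_i)\langle y_l\rangle$. By (1) and 3.2, the residue of $T_{il}$ in $k$ is $L(\lambda_i)(y_l)$. Since $L$ restricts to an automorphism of $H^1(D)^{E_Q}$, the matrix $(T_{il})$ is invertible over $Z_Q$.

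For $z\in Z_Q$, use (4) to write $dz=\sum z_i\nu_i$ with $z_i=y_i^{-1}\{z,y_i\}\in I$. Then
$$0=d(dz)=\sum_i\big(z_i\,d\nu_i\pm dz_i\cup\nu_i\big).\tag{5}$$
For odd $p$, the cup products vanish on $\langle y_l\rangle$. So $\sum_iz_iT_{il}=0$ for all $l$, and $dz=0$.

For $p=2$, evaluating (5) at $y_l$ gives
$$\sum_iz_iT_{il}=y_l\{z_l,y_l\}=y_l[dy_l,z_l].$$
Let $\mathfrak a$ be the ideal generated by all the $z_i$, as $z$ ranges over $Z_Q$. Then $dy_l\in\sum_i\mathfrak a\nu_i$, so the right side lies in $\sum_i\mathfrak a[\nu_i,z_l]$. Each $[\nu_i,z_l]$ lies in the radical of $Z_Q$. For $Q<D$ this holds because it lies in the proper ideal $I$. For $Q=D$ it holds because $z_l\in\mathfrak j^2$ by 3.2. Nakayama's lemma gives $\mathfrak a=0$. This completes the induction.

By (2), we now have $\operatorname{alt}(r_Q\xi_Q)=0$ for all $Q$. So $r_Q((\beta\xi)_Q)=0$ for all $Q$, and $\beta\xi=0$ by 2.1. Exactness of $\beta$ and 3.1 give $\xi\in N$. Finally, the kernel of $d_\Lambda$ on $HH^1(A)$ is $d_\Lambda(Z(A))=0$. $\square$

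Let $\Gamma=\operatorname{Aut}(A)^0$, with its reduced structure. For $\gamma\in\Gamma$, let $\gamma\Lambda$ be the same order, with its identification modulo $p$ composed with $\gamma$.

**Proposition 3.4.** *There is $\gamma\in\Gamma$ with $\xi(\gamma\Lambda)=0$.*

*Proof.* The orders $\gamma\Lambda$ all satisfy (i) and (ii). So by 3.3 we have a map
$$F_\Lambda:\Gamma\to N,\qquad\gamma\mapsto\xi(\gamma\Lambda).$$

It is a morphism of varieties. Indeed, the smooth affine algebra $k[\Gamma]$ lifts to a smooth $W/p^2$-algebra. Lift the matrix of the universal automorphism to an invertible matrix $g$ over that algebra, and transport the multiplication $m_\Lambda$ of $\Lambda$ by $g$. Then $(g\cdot m_\Lambda-m)/p$ is a cocycle with coefficients in $k[\Gamma]$. By smoothness every $k$-point lifts to a $W/p^2$-point, so the class of this cocycle specialises to $F_\Lambda(\gamma)$ at each $\gamma$.

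A tangent vector at the identity is a derivation $\delta$ of $A$. It lifts to a point over $(W/p^2)[\varepsilon]$, with $\varepsilon^2=0$, at which $g$ becomes $(1+ph)(1+\varepsilon\tilde\delta)$. The second factor changes $m_\Lambda$ by $-\varepsilon[m_\Lambda,\tilde\delta]$, and the first changes it by $p$ times a coboundary. So the differential of $F_\Lambda$ at the identity is $\delta\mapsto-d_\Lambda\delta$.

By 3.3, the kernel of this differential consists of inner derivations. By 2.4, its rank is therefore at least $\dim N$. Hence $F_\Lambda$ is dominant, and its image contains a dense open subset of $N$.

By 2.1 the same applies to $F_B$. So the two images meet, say $\xi(\gamma_1\Lambda)=\xi(\gamma_2B)$. Then $\gamma=\gamma_2^{-1}\gamma_1$ has the required property. $\square$

It remains to pass from $W/p^2$ to $W$, which we do by successive approximation.

*Proof of Theorem C.* By 3.4, after replacing $\Lambda$ by some $\gamma\Lambda$, we may assume that its multiplication is $m+p^n\mu$ with $n=2$. We show that for any $n\ge2$, a linear change of coordinates congruent to $1$ modulo $p^{n-1}$ raises $n$ by one. The product of these changes converges to the required isomorphism.

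Associativity gives $\partial\mu=-p^n\mu\circ\mu$. So the class of $\bar\mu$ is killed by $\beta$, and lies in $\beta HH^1(A)$. Let $\delta$ be a linear endomorphism of $B$ which reduces to a derivation, and put $g=1+p^{n-1}\delta$. Then
$$g^{-1}m(g\otimes g)\equiv m+p^n(\partial\delta/p)+p^{2n-2}\,\delta\cup\delta\pmod{p^{n+1}} .$$
Adding a multiple of $p$ to $\delta$ changes $\partial\delta/p$ by an arbitrary coboundary. If $n\ge3$, or if $p$ is odd, the last term contributes nothing in cohomology, and we can choose $\delta$ to reproduce $\mu$ modulo $p$.

If $n=p=2$, we need the map $\delta\mapsto\beta\delta+\delta^2$ to send $HH^1(A)$ onto $\beta HH^1(A)$. It takes values there, since $\beta(\delta^2)=0$. It is a homomorphism of additive algebraic groups whose differential $\beta$ is surjective. As $k$ is algebraically closed, it is surjective. $\square$

*Proof of Theorem B.* The order of a defect group is the exponent of the cokernel of the Cartan matrix. Its rank is the largest complexity of a module in the block. Both are preserved by all three kinds of equivalence. So $c$ also has an elementary abelian defect group, and $B'$ satisfies (i) and (ii) by 2.1.

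We construct a lift $\Lambda$ of $A$ satisfying (i) and (ii), together with a lift $\tilde X$ of $X$ inducing an equivalence between $\Lambda$ and $B'$. Transporting $\tilde X$ along the isomorphism of Theorem C then gives the result.

Suppose first that $X$ is a two-sided tilting complex. On the right it restricts to a tilting complex $T$ over $A'$ with endomorphism algebra $A$. By [16], $T$ lifts to a tilting complex $\tilde T$ over $B'$, whose endomorphism algebra $\Lambda$ is an order lifting $A$. By [17], $\tilde T$ is the restriction of a two-sided tilting complex $\tilde X$ of $\Lambda$-$B'$-bimodules. The reduction of $\tilde X$ and the complex $X$ have the same restriction $T$, with the same action of $A$. So one composed with the inverse of the other is the bimodule $A$, and they are isomorphic.

The derived equivalence given by $\tilde X$ preserves Hochschild cohomology [17] and commutes with reduction on Grothendieck groups. So $\Lambda$ satisfies (i) and (ii). If $X$ is a Morita bimodule, then $\tilde T$ is a progenerator and we take $\tilde X=\tilde T$.

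Suppose now that $X$ induces a stable equivalence of Morita type. Then $X$ is projective on both sides, and the adjunction maps
$$A\to\operatorname{End}_{A'^{\mathrm{op}}}(X),\qquad A'\to\operatorname{End}_A(X)^{\mathrm{op}}$$
are injective with projective bimodules as cokernels. Lift $X$ to a projective right $B'$-module $\tilde X$, and let $\Omega$ be its endomorphism order. The successive obstructions to lifting $A\subseteq\bar\Omega$ to a subalgebra of $\Omega/p^n\Omega$ lie in $HH^2(A,\bar\Omega/A)$. This group is zero, because projective $A$-bimodules are injective. We obtain an order $\Lambda\subseteq\Omega$ lifting $A$, which makes $\tilde X$ a bimodule.

A lattice with projective reduction is projective. So $\tilde X$ is projective on both sides, and its adjunction maps have projective cokernels. By Nakayama's lemma, these cokernels have no Hochschild cohomology in positive degrees. Hence
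$$HH^n(\Lambda)\cong\operatorname{Ext}^n_{\Lambda\otimes B'^{\mathrm{op}}}(\tilde X,\tilde X)\cong HH^n(B')\qquad(n>0),$$
which gives (i). The Grothendieck group of $A$ is generated by projective modules and modules $X\otimes_{A'}U$. Since projectives lift and $B'$ satisfies (ii), so does $\Lambda$. $\square$

*Proof of Theorem A.* Theorem B gives the equivalence over $W$. Extend scalars to $\mathcal O$. $\square$

**Remark 3.5.** Neither hypothesis in Theorem C can be omitted. For $A=kC_p$, the lift $W[t]/(t^p)$ satisfies only (ii), and $W[x]/(x^p-1-p)$ satisfies only (i).

The proof of 3.4 forces equality in 2.4. Since $\beta$ is injective on $HH^1(A)$, and $\rho(HH^1(A))=H^1(D)^E$ by 2.2, we obtain
$$\dim\operatorname{Out}(A)=\dim_kHH^1(A)-\operatorname{rank}C_D(E).$$

The argument uses the exponent of $D$ through condition (i) and Lemma 2.3. It does not settle the corresponding question for abelian defect groups of exponent greater than $p$.
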